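\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\calE}{\mathcal E}
\newcommand{\calI}{\mathcal I}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\bigO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Qeff}{Q_{\mathrm{eff}}}
\newcommand{\dtau}{\frac{d\tau}{\tau^{1+s}}}

\begin{document}

\title[Local laws and separation for Riesz gases]{Local laws and separation of points for Riesz gases below the Coulomb exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

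\begin{abstract}
In this note we prove local laws, valid down to the interparticle distance, for Riesz gases in $\R^d$ and on the sphere $S^d$. They hold for every exponent $0\le s<d$, in particular in the sub-Coulomb range $s<d-2$, and at any fixed temperature, including zero. As a consequence, $n$ points of minimal Riesz or logarithmic energy on $S^d$ are separated by a constant times $n^{-1/d}$ in every dimension, which answers a long-standing question. We also obtain covering and discrepancy estimates for such points, and equicontinuity of the microscopic one-point densities.
\end{abstract}

\subjclass[2020]{82B21; 60K35; 31C20}
\keywords{Riesz gas; local law; minimal energy points; separation; Lagrange function; one-point density}

\maketitle

\section{Introduction and main results}

A local law says that the energy of a gas of repelling particles is shared out evenly, even between regions which hold only a few particles. For the Riesz interaction $|y|^{-s}$ in dimension $d$, such laws have been available for $s\ge d-2$. The same threshold appears in the older problem of showing that points of minimal energy on a sphere are well separated. In this note we remove the threshold in both problems.

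Fix $d\ge1$ and $0\le s<d$, and put
$$a=d-s,\qquad g(y)=\begin{cases}|y|^{-s},&s>0,\\ -\log|y|,&s=0.\end{cases}$$
Let $M_1\subset\R^p$ be either $\R^d$ (with $p=d$) or the unit sphere $S^d$ (with $p=d+1$). Distances are Euclidean, $dy$ is the $d$-dimensional volume, and $B(x,r)$ is a closed ball in the manifold at hand.

We consider an external potential $Q:M_1\to\R\cup\{+\infty\}$ whose equilibrium measure has compact support and bounded density. Precisely, we assume that there are a compactly supported probability measure $\sigma=\rho\,dy$ with $\rho\in L^\infty$ and a constant $c_Q$ such that $\Qeff:=g*\sigma+Q-c_Q$ satisfies
\begin{equation}\label{ass}
\Qeff\ge0,\qquad \Qeff=0\ \text{ on }\supp\sigma,\qquad \int_{M_1}e^{-\Qeff}\,dy<\infty.
\end{equation}
Fix $\rho_0>0$ and $0<r_0\le2$. A point is a \emph{bulk point} if $\rho\ge\rho_0$ a.e.\ within distance $r_0$ of it. The model case is the sphere with $Q=0$, where $\sigma$ is uniform and all points are bulk points with $r_0=2$.

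The Riesz gas $\{z_j\}_1^n$ at inverse temperature $\beta$ has the law
$$d\Prob_n^\beta=\frac1{Z_n^\beta}e^{-\beta n^{-s/d}H_n}\,dz_1\cdots dz_n,\qquad H_n=\sum_{i<j}g(z_i-z_j)+n\sum_jQ(z_j).$$
We fix $\beta_0>0$ and allow all $\beta\in[\beta_0,\infty]$. By $\Prob_n^\infty$ we mean the point mass at an arbitrary minimizer of $H_n$, and we put $e^{-\infty}=0$.

Now magnify all distances by $L=n^{1/d}$, keeping the names of the points. The particles then live in $M=L\cdot M_1$, at typical distance $1$ from each other. We write
$$\nu=\sum_j\delta_{z_j},\qquad \mu=\rho(y/L)\,dy,\qquad f=\nu-\mu,\qquad U=g*f .$$
Thus $f$ has total mass zero and $U$ is its potential. Up to an additive constant, $n^{-s/d}H_n$ becomes
\begin{equation}\label{split}
H=F+\sum_j\zeta(z_j),\qquad F=\frac12\iint_{\ne}g(y-y')\,df(y)\,df(y'),
\end{equation}
where $\zeta(y)=L^a\Qeff(y/L)$ and the symbol $\ne$ means that the diagonal is removed.

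To localize $F$ we split $g$ according to scale. Let $m=5d$, and let $b$ be the Bessel kernel on $\R^p$ with $(1-\Delta)^mb=c_*\delta_0$. Put $b_\tau(y)=b(y/\tau)$. If $s>0$ we choose $c_*>0$ so that
$$g=\int_0^\infty b_\tau\,\dtau.$$
If $s=0$ we choose it so that $b(0)=1$. The formula then holds up to an additive constant, once $b_\tau$ is replaced by $b_\tau-1$ for $\tau>1$. In both cases we set
$$g_{<t}=\int_0^tb_\tau\,\dtau>0,\qquad g_{>t}=g-g_{<t}.$$
Write $(1+|\xi|^2)^m=\sum_{|\alpha|\le m}c_\alpha\xi^{2\alpha}$. The energy density at scale $\tau$ is the following function on $\R^p$:
$$e_\tau=c_*^{-1}\tau^{-p}\sum_{|\alpha|\le m}c_\alpha\tau^{2|\alpha|}(\partial^\alpha u_\tau)^2,\qquad u_\tau=b_\tau*f.$$
For $r\ge1$ we define the \emph{local energy} by
$$\calE(x,r)=\nu(B(x,r))+\sum_{z_i\in B(x,r)}\sum_{j\ne i}g_{<1}(z_i-z_j)+\int_1^r\int_{|y-x|\le r}e_\tau\,dy\,\dtau.$$
All terms are nonnegative, and we shall see that $\calE(x,\infty)=2F+\bigO(n)$. Finally, put
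$$\Lambda(r)=1\quad(s>0),\qquad \Lambda(r)=1+\log r\quad(s=0).$$

In the following statements $x\in M$ is a (magnified) bulk point and $n\ge n_0$. The constants $n_0,c,C$ depend only on $d,s,Q,r_0,\rho_0,\beta_0$.

\begin{thm}[Local law]\label{law}
For all $\beta\in[\beta_0,\infty]$, $r\ge1$ and $E\ge r^d\Lambda(r)$,
$$\Prob_n^\beta(\{\calE(x,r)>CE\})\le Ce^{-\beta E}.$$
In particular, every minimizer satisfies $\calE(x,r)\le Cr^d\Lambda(r)$.
\end{thm}

For $s>0$ this is the optimal order $r^d$. Taking $r=1$ and using the second term of $\calE$, we also see that the number of particles in a unit ball has a sub-Gaussian tail.

\begin{rem}
Local laws for the planar Coulomb gas were proved at mesoscopic scales in \cite{Le,BBNY}. Armstrong and Serfaty \cite{AS} reached the microscale for $s=d-2$ in all dimensions $d\ge2$, and Peilen and Serfaty \cite{PS} treated $d-2<s<d$. See also \cite{BMP,Bo} for $d=1$ and \cite{PRN} for minimizers. For $d\ge2$ these works rely on a second order equation for the potential, possibly in one extra variable, which is not available when $s<d-2$; cf.\ \cite{Se}. In that range we know only of global estimates, such as those in \cite{NRS,HRS}.
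\end{rem}

Our second result concerns the potential and smooth statistics. Put
$$\osc(x,r)=\min_{\kappa\in\R}\,r^{-d}\int_{B(x,r)}|U-\kappa|\,dy.$$
With $k=2d+1$ and $\nabla$ the covariant derivative on $M$, let
$$[\varphi]_{x,r}=\sup_{y\in M}\Big(1+\frac{|y-x|}r\Big)^{3d+1}\sum_{j=0}^kr^j|\nabla^j\varphi(y)|.$$

\begin{thm}[Rigidity]\label{rig}
If $1\le r\le r_0L$ and $\Lambda(r)\le\lambda\le cr^a$, then
\begin{align*}
\Prob_n^\beta(\{\osc(x,r)>C\lambda\})&\le Ce^{-\beta\lambda^2r^s},\\
\Prob_n^\beta\Big(\Big\{\sup_{[\varphi]_{x,r}\le1}|f(\varphi)|>C\lambda^{1/2}r^{(d+s)/2}\Big\}\Big)&\le Ce^{-\beta\lambda r^d}.
\end{align*}
\end{thm}

Let $R_n^\beta$ be the one-point density of the magnified system with respect to $dy$.

\begin{thm}[Upper bound and equicontinuity]\label{equi}
Fix a finite $\beta\ge\beta_0$. There is a constant $C_\beta$, independent of $n$ and $x$, such that $R_n^\beta\le C_\beta$ on $B(x,1)$. Suppose moreover that $s<d-1$, and that $\beta\ge1$ if $s=0$. Then
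$$|R_n^\beta(y)-R_n^\beta(y')|\le C_\beta|y-y'|,\qquad y,y'\in B(x,1).$$
\end{thm}

The upper bound for Coulomb gases is due to Thoma \cite{Th}. The Lipschitz bound for planar Hele-Shaw potentials is due to Ameur and Troedsson \cite{AT}, whose condition $\beta\ge1/2$ reads $\beta\ge1$ in our normalization. Both of those results also hold at the edge.

Every point within distance $r_0L/2$ of $x$ is a bulk point for the parameter $r_0/2$. So Theorems \ref{law} and \ref{equi}, together with the Arzel\`a--Ascoli theorem, give the following. (On the sphere we use normal coordinates about $x$.)

\begin{cor}
For fixed finite $\beta$, the laws of the configurations seen from a bulk point form a relatively compact family of point processes in $\R^d$. Under the hypotheses of the second part of Theorem \ref{equi}, every subsequence of their one-point densities has a further subsequence converging locally uniformly to a Lipschitz function.
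\end{cor}

\subsection{Minimal energy points on the sphere}
We now return to the unit sphere and take $Q=0$, $\beta=\infty$.

\begin{thm}[Separation]\label{sep}
Let $d\ge2$ and $0\le s<d$. There are $c,C>0$, depending only on $d$ and $s$, such that every configuration $\{z_j\}_1^n\subset S^d$ minimizing $\sum_{i<j}g(z_i-z_j)$ has the following properties.
\begin{enumerate}
\item[(i)] $|z_i-z_j|\ge cn^{-1/d}$ for all $i\ne j$.
\item[(ii)] Each point of $S^d$ is within distance $Cn^{-1/d}$ of some $z_j$.
\item[(iii)] If $s<d-1$, then for every spherical cap $D$,
$$\Big|\frac{\#\{j\,;\,z_j\in D\}}n-\sigma(D)\Big|\le Cn^{-1/d}.$$
\end{enumerate}
\end{thm}

The order $n^{-1/d}$ in (i) and (ii) is best possible, by comparison of volumes. Statement (i) was proved by Dahlberg \cite{Da} for $s=d-1$, in \cite{RSZ} for the logarithmic energy on $S^2$, in \cite{KSS,DS} for $d-2<s<d$, and in \cite{DM,BDS} for $s=d-2$. For $0<s<d-2$, Damelin and Maymeskul \cite{DM} obtained the weaker order $n^{-1/(s+2)}$. Separation of the optimal order for $s<d-2$, which includes the logarithmic energy on $S^d$ for all $d\ge3$, has been expected but unproved; see \cite{BG,BHS}. Statement (iii) should be compared with the bound $n^{-2/(d(d-s+1))}$ of Marzo and Mas \cite{MM} for $0\le s\le d-2$.

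\subsubsection*{The method}
The proof of equicontinuity in \cite{AT} rests on an identity from \cite{A} (see also \cite{CMMO}), which expresses the one-point function as a moment of a random weighted Lagrange polynomial $\ell_j$. The relevant power of $|\ell_j(w)|$ is the factor by which the Boltzmann weight changes when $z_j$ is moved to $w$, and the identity comes from exchanging $z_j$ and $w$.

This makes sense without any polynomials, and for many particles at once. We move a small random fraction of the particles near $x$ to places where $U$ is low. The exchange identity says that little energy can be gained in this way. The outcome is a Caccioppoli inequality for $U$, which we iterate over scales. No maximum principle is needed.

The use of Jensen's inequality after moving particles follows \cite{Th} and \cite[Section 2]{AT}, and bootstraps over scales are basic in \cite{Le,BBNY,AS}. A decomposition of Riesz kernels into Bessel kernels is used in \cite{HRS}.

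\subsubsection*{Notational remark}
We write $\gamma(\varphi)=\int\varphi\,d\gamma$ and $G(\gamma,\gamma')=\iint g(y-y')\,d\gamma(y)\,d\gamma'(y')$. We abbreviate $\Prob=\Prob_n^\beta$, with expectation $\E$, and put $U_{<t}=g_{<t}*f$, $U_{>t}=g_{>t}*f$. Configurations always have $H<\infty$, so their points are distinct. Unnumbered constants $c,C$ may change from line to line.

\subsubsection*{Plan of this paper}
Section \ref{prel} contains estimates for the potential. In Section \ref{lagr} we prove the exchange identity and the Caccioppoli inequality. Theorems \ref{law} and \ref{rig} are proved in Section \ref{iter}, Theorem \ref{sep} in Section \ref{sepa}, and Theorem \ref{equi} in Section \ref{equic}. Section \ref{conc} has some concluding remarks.

\section{Preliminary estimates for the potential}\label{prel}

\subsection{Bessel kernels}
The kernel $b$ is a positive multiple of $\int_0^\infty t^{m-1-p/2}e^{-t-|y|^2/4t}\,dt$, see \cite[Chapter V]{St}. It is radial, positive definite and of class $C^{2k}$. Its derivatives of order at most $2k$ are $\bigO(e^{-|y|/2})$, and $b(y)\ge ce^{-|y|}$.

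It follows that $g_{<1}=g+\bigO(1)$ and $|\nabla g_{<1}|\le C|y|^{-s-1}$ for $|y|\le1$, while $g_{<1}+|\nabla g_{<1}|\le Ce^{-|y|/2}$ for $|y|\ge1$. By scaling,
\begin{equation}\label{short}
\int_Mg_{<t}(y-y')\Big(1+\frac{|y-y'|}t\Big)^{6d}dy'\le Ct^a,\qquad y\in M,\ t>0.
\end{equation}
For $t\ge1$ we also have
\begin{equation}\label{long}
g_{>t}(y)=g_{>t}(0)+\int_t^\infty(b_\tau(y)-b(0))\,\dtau,\qquad |g_{>t}(0)|\le C\Lambda(t).
\end{equation}

For a finite signed measure $\gamma$, put $\|\gamma\|_\tau^2=\iint b_\tau(y-y')\,d\gamma\,d\gamma$. The function $v=b_\tau*\gamma$ belongs to $H^m(\R^p)$ and satisfies $(1-\tau^2\Delta)^mv=c_*\tau^p\gamma$. Hence
\begin{equation}\label{dual}
\gamma(\varphi)=c_*^{-1}\tau^{-p}\sum_{|\alpha|\le m}c_\alpha\tau^{2|\alpha|}\int_{\R^p}\partial^\alpha v\,\partial^\alpha\varphi,\qquad \varphi\in H^m(\R^p).
\end{equation}
In particular $\|f\|_\tau^2=\int_{\R^p}e_\tau$. The Sobolev embedding theorem gives
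\begin{equation}\label{sob}
|u_\tau(y)|^2+\tau^2|\nabla u_\tau(y)|^2\le C\int_{|y'-y|\le\tau}e_\tau\,dy'.
\end{equation}

\subsection{Weighted oscillation}
For any $x\in M$ and $t>0$ let
$$w_{x,t}(y)=\Big(1+\frac{|y-x|}t\Big)^{-d-a},\qquad W_\kappa(x,t)=t^{-d}\int_Mw_{x,t}\,|U-\kappa|\,dy,$$
and put $W(x,t)=\min_\kappa W_\kappa(x,t)$. Clearly $\osc\le4^dW$. Comparing the weights, we find for $t\le t'$ that
\begin{equation}\label{comp}
\begin{gathered}
(t/t')^dW_\kappa(x,t)\le W_\kappa(x,t')\le(t'/t)^aW_\kappa(x,t),\\
W_\kappa(x',t)\le(1+|x-x'|/t)^{d+a}W_\kappa(x,t).
\end{gathered}
\end{equation}

We also need a relation between two scales. Let $r\le2L$ and $K\ge1$, and let $\kappa,\kappa'$ be optimal for $W(x,r)$ and $\osc(x,r)$, respectively. Integration over $B(x,r)$ gives $|\kappa-\kappa'|\le CW(x,r)$, so $W_{\kappa'}(x,r)\le CW(x,r)$. Outside $B(x,r)$ we have $w_{x,r/K}\le(2/K)^{d+a}w_{x,r}$. Splitting the integral $W_{\kappa'}(x,r/K)$ at $\partial B(x,r)$, we obtain
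\begin{equation}\label{two}
W(x,r/K)\le K^d\osc(x,r)+C_0K^{-a}W(x,r),
\end{equation}
with $C_0$ independent of $K$.

\begin{lem}\label{stat}
For all $x\in M$ and $t>0$, with $t\le2L$ on the sphere,
$$|f(\varphi)|\le Ct^s[\varphi]_{x,t}W(x,t).$$
\end{lem}

\begin{proof}
Suppose first that $[\varphi]_{x,t}\le1$ and $\supp\varphi\subset B(x,t/20)$. We claim that there is a function $h$ on $M$ with
\begin{equation}\label{inv}
g*h=\varphi+\mathrm{const.},\qquad \int_Mh=0,\qquad |h|\le Ct^{-a}w_{x,t}.
\end{equation}
Given this, $|f(\varphi)|=|\int h\,(U-\kappa)|\le Ct^sW_\kappa(x,t)$ for every $\kappa$.

On $\R^d$ the Fourier transform of $g$ is a multiple of $|\xi|^{-a}$ away from $0$, and we let $h$ be the corresponding multiple of $(-\Delta)^{a/2}\varphi$. Then $|h|\le Ct^{-a}$ because $k>a+d$. The decay follows because the kernel of $(-\Delta)^{a/2}$ is smooth away from $0$ and homogeneous of degree $-d-a$. Also $\int h=\hat h(0)=0$. Finally $g*h-\varphi$ is a polynomial of sublinear growth, hence constant, and it vanishes if $s>0$.

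On the sphere, let $\Pi:\R^d\to M$ be the inverse stereographic projection from $-x$ onto the tangent plane at $x$, and put $q(v)=(1+|v|^2/4L^2)^{-1}$. Then $\Pi(0)=x$, the volume element is $q^d\,dv$, and
$$|\Pi v-\Pi v'|=q(v)^{1/2}q(v')^{1/2}|v-v'|.$$
Let $\tilde h$ be the function just constructed for $q^{s/2}\varphi\circ\Pi$, and define $h$ by $h\circ\Pi=q^{-(d+a)/2}\tilde h$. A change of variables gives $g*h=\varphi$ if $s>0$. If $s=0$ it gives $\int h=0$ and $g*h=\varphi+\mathrm{const.}$ The bound in \eqref{inv} follows from
$$q(v)^{1/2}(1+|v|/t)\ge\max\{1,|\Pi v-x|/t\}.$$
If $s>0$, then $g*1$ is a constant multiple of $L^a$, so the mean value of $h$ is $\bigO(t^dL^{-d-a})$. This is at most $Ct^{-a}\min w_{x,t}$, and we may subtract it. The claim is proved.

A general $\varphi$ is cut by a partition of unity into pieces supported in balls $B(x_i,t/20)$ of bounded overlap. By \eqref{comp}, the $i$:th piece contributes at most
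$$Ct^s[\varphi]_{x,t}(1+|x_i-x|/t)^{d+a-3d-1}W(x,t).$$
These bounds are summable, since $a\le d$.
\end{proof}

The next lemma is a substitute for the Bernstein inequality in \cite{AT}.

\begin{lem}\label{bern}
For all $x\in M$, $1\le t\le L$ and $\kappa\in\R$,
$$\sum_{j=0}^kt^j|\nabla^j(U_{>t}-\kappa)(x)|\le CW_\kappa(x,t).$$
\end{lem}

\begin{proof}
Let $y\in B(x,t)$. By \eqref{long},
$$\nabla^kU_{>t}(y)=\int_t^\infty f(\varphi_\tau)\,\dtau,\qquad \varphi_\tau=\nabla_y^kb_\tau(y-\cdot).$$
On $\R^d$, and on the sphere when $\tau\le L$, we have $[\varphi_\tau]_{y,\tau}\le C\tau^{-k}$. Then Lemma \ref{stat} and \eqref{comp} give
$$|f(\varphi_\tau)|\le C\tau^{s-k}(\tau/t)^aW(x,t).$$
On the sphere with $\tau>L$ we have $[\varphi_\tau]_{y,L}\le CL^{1-k}/\tau$, and so
$$|f(\varphi_\tau)|\le CL^{s-k}(L/\tau)(L/t)^aW(x,t).$$
Since $k>a$, integration in $\tau$ yields $t^k|\nabla^kU_{>t}|\le CW(x,t)$ on $B(x,t)$.

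Next let $\psi$ be supported in $B(x,t)$, with $[\psi]_{x,t}\le1$. Convolution with $g_{<t}$ commutes with the isometries of $M$, so derivatives may be moved onto $\psi$. Thus \eqref{short} gives $[g_{<t}*\psi]_{x,t}\le Ct^a$. By Lemma \ref{stat},
$$\Big|\int\psi\,(U_{>t}-\kappa)\Big|=\Big|\int\psi\,(U-\kappa)-f(g_{<t}*\psi)\Big|\le Ct^dW_\kappa(x,t).$$

Now expand $U_{>t}-\kappa$ by Taylor's formula in normal coordinates at $x$. The remainder of order $k$ is $\bigO(W(x,t))$ on $B(x,t)$. Hence the Taylor polynomial, which has degree less than $k$, also satisfies the last estimate for all such $\psi$. All norms on a finite-dimensional space are equivalent, so its coefficients of degree $j$ are $\bigO(t^{-j}W_\kappa(x,t))$. As $t\le L$, the same bounds hold for the covariant derivatives.
\end{proof}

\subsection{The global bound}
Write $\calE_\infty=\calE(x,\infty)$, which does not depend on $x$. Split $g=g_{<1}+g_{>1}$ in \eqref{split}. Since $\mu$ has bounded density, \eqref{short} and \eqref{long} give $\calE_\infty=2F+\bigO(n)$.

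\begin{lem}\label{glob}
For all $E>0$,
$$\Prob(\{\calE_\infty>C(n\Lambda(L)+E)\})\le e^{-\beta E}.$$
Moreover, for all $x\in M$ and $r\ge1$,
$$W(x,r)\le Cnr^{-d}+Cr^{-s/2}\calE_\infty^{1/2}.$$
\end{lem}

\begin{proof}
For independent points with law $\mu/n$, the mean of $H$ is $-G(\mu,\mu)/2n\le Cn\Lambda(L)$. Since $F\le H$, this proves the first claim when $\beta=\infty$.

For finite $\beta$, Jensen's inequality gives
$$Z:=\int_{M^n}e^{-\beta H}\ge(n/\|\rho\|_\infty)^ne^{-C\beta n\Lambda(L)}.$$
Take $n_0$ so large that $\beta_0L^a\ge1$. Then $\int e^{-\beta\zeta}\le Cn$ by \eqref{ass}, and
$$\E e^{\beta F}\le\frac1Z\Big(\int_Me^{-\beta\zeta}\Big)^n\le e^{C\beta n\Lambda(L)}.$$
Markov's inequality now proves the first claim.

For the second, let $\kappa$ be a median of $U$ with respect to $w_{x,r}\,dy$. Put $\psi=r^{-d}w_{x,r}\sgn(U-\kappa)$, where on $\{U=\kappa\}$ the sign is given a value in $[-1,1]$ which makes $\int\psi=0$. Then $W(x,r)=\int\psi U$. We have $|\int\psi U_{<1}|\le Cnr^{-d}$ by \eqref{short}. By the Cauchy--Schwarz inequality,
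$$\Big|\int\psi U_{>1}\Big|\le\int_1^\infty\|\psi\|_\tau\|f\|_\tau\,\dtau\le G(\psi,\psi)^{1/2}\calE_\infty^{1/2}.$$
Finally $G(\psi,\psi)\le Cr^{-s}$. (If $s=0$, use $\int\psi=0$ to replace $g(y)$ by $g(y/r)$.)
\end{proof}

\section{Lagrange functions and a Caccioppoli inequality}\label{lagr}

In this section $x$ is a bulk point, $1\le r\le r_0L$, and
$$\chi(y)=(1+|y-x|^2/r^2)^{-3d},\qquad y\in\R^p.$$
The derivatives of $\chi$ of order $j$ are bounded by $C_jr^{-j}\chi$.

\subsection{The exchange identity}
Let $I\subset\{1,\ldots,n\}$ and $w\in M^I$. Denote by $z^{I,w}$ the configuration obtained from $z=(z_j)_1^n$ on replacing $z_i$ by $w_i$ for $i\in I$. We define the \emph{Lagrange function}
$$\ell_I(w)=e^{H(z)-H(z^{I,w})}.$$
For the planar Coulomb gas and $I=\{j\}$, this is the modulus of the usual weighted Lagrange polynomial.

Fix $0<\theta\le1/2$, and let $\beta$ be finite. Put $\bar\chi=\chi/\int_M\chi$ and
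\begin{gather*}
p_I(z)=\prod_{i\in I}\theta\chi(z_i)\prod_{i\notin I}(1-\theta\chi(z_i)),\\
\calL(z)=\sum_Ip_I(z)\int_{M^I}\ell_I(w)^\beta\prod_{i\in I}\bar\chi(w_i)\,dw.
\end{gather*}
The product $p_I(z)\prod_{i\in I}\bar\chi(w_i)$ does not change when $z_i$ and $w_i$ are exchanged for all $i\in I$. Moreover $\ell_I(w)^\beta e^{-\beta H(z)}=e^{-\beta H(z^{I,w})}$. Making this exchange in the integral which defines $\E\calL$, we get
\begin{equation}\label{exch}
\E\calL\le\E\sum_Ip_I=1,
\end{equation}
with equality if $Q$ is finite everywhere.

Next let $\omega$ be a probability measure on $\supp\mu$ with density at most $A_0\bar\chi$, where $A_0\ge1$. Select each particle $z_j$ independently with probability $\theta\chi(z_j)$, and move the selected ones to independent positions with law $\omega$. Let $T_\omega H(z)$ be the mean value of $H$ after this operation. By Jensen's inequality,
$$\calL(z)\ge\sum_Ip_I(z)A_0^{-\#I}\int\ell_I^\beta\,d\omega^{\otimes I}\ge\exp\big(\beta(H-T_\omega H)(z)-\theta\nu(\chi)\log A_0\big).$$
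The left hand side does not involve $\omega$, so $\omega$ may be chosen depending on $z$. Put $\xi=\beta^{-1}\log^+\calL$. For $\beta=\infty$ put $\xi=0$, and note that then $H\le T_\omega H$. We arrive at the following.

\begin{lem}\label{move}
There is a random variable $\xi=\xi(r,\theta)\ge0$ such that $\Prob(\{\xi>E\})\le e^{-\beta E}$ for $E>0$ and, for all $\omega$ as above,
$$H-T_\omega H\le\xi+\beta_0^{-1}\theta\nu(\chi)\log A_0.$$
\end{lem}

\subsection{Positivity at a single scale}

\begin{lem}\label{gard}
There is $\eps=\eps(d)\in(0,1/2]$ such that for $0<\tau\le\eps r$,
$$f(\chi u_\tau)\ge\frac12\int_{\R^p}\chi e_\tau,\qquad \|\chi f\|_\tau^2\le C\int_{\R^p}\chi e_\tau.$$
\end{lem}

\begin{proof}
For $\tau\le r$ and $v\in H^m$, Leibniz' rule gives
$$\tau^{|\alpha|}|\partial^\alpha(\chi v)-\chi\partial^\alpha v|\le C\frac\tau r\,\chi\sum_{|\alpha'|<|\alpha|}\tau^{|\alpha'|}|\partial^{\alpha'}v|.$$
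With $v=u_\tau$, formula \eqref{dual} yields $f(\chi u_\tau)\ge(1-C\tau/r)\int\chi e_\tau$. With $v=b_\tau*(\chi f)$ it yields
$$\|\chi f\|_\tau^2=f(\chi v)\le C\Big(\int\chi^2e_\tau\Big)^{1/2}\|\chi f\|_\tau,$$
and $\chi^2\le\chi$.
\end{proof}

\subsection{The Caccioppoli inequality}
Suppose now that $t:=\eps r\ge1$. We suppress the bulk point from the notation and write
\begin{gather*}
P=\sum_{i\ne j}\chi(z_i)g_{<1}(z_i-z_j),\qquad D=\int_1^t\int_{\R^p}\chi e_\tau\,dy\,\dtau,\\
Y(r)=r^sW(r)^2.
\end{gather*}

\begin{lem}\label{cacc}
There are constants $\theta_0,c_1>0$ and $C_1\ge1$ with the following property. Let $1/\eps\le r\le r_0L$ and $0<\theta\le\theta_0$, and suppose that $W(r)\le c_1r^a$. Then $\nu(\chi)\le C_1r^d$, and for every $\delta\in[0,1/2]$,
$$P+D+\delta r^d\osc(r)\le C_1\Big(r^d\Lambda(r)+Y(r)+\theta\delta^2r^{d+a}+\frac{\xi(r,\theta)}\theta\Big).$$
\end{lem}

\begin{proof}
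Write $W,Y,\Lambda$ for the values at $r$, and choose $\kappa$ with $W=W_\kappa$. Since $x$ is a bulk point,
$$cr^d\le\mu(\chi)\le\mu(\chi^{5/6})\le Cr^d.$$
By Lemma \ref{stat}, $|f(\chi)|+|f(\chi^{5/6})|\le Cr^sW$. So if $c_1$ is small,
\begin{equation}\label{mass}
|f(\chi)|\le\mu(\chi)/2,\qquad \nu(\chi)\le\nu(\chi^{5/6})\le Cr^d.
\end{equation}

\smallskip
\emph{Step 1: choice of $\omega$.}
Let $\kappa'$ be a median of $U$ with respect to $\chi\mu$. Put $h=-\delta\sgn(U-\kappa')$, defined on $\{U=\kappa'\}$ so that $|h|\le\delta$ and $\mu(h\chi)=0$. Set
$$\eta=\Big(h+\frac{f(\chi)}{\mu(\chi)}\Big)\chi\mu,\qquad \omega=\frac{\chi\mu+\eta}{\nu(\chi)}.$$
By \eqref{mass}, $\omega$ is a probability measure with density at most $Cr^{-d}\chi$. Thus Lemma \ref{move} applies with a fixed $A_0$. We record that
\begin{equation}\label{eta}
|\eta|\le C(\delta+r^{-a}W)\chi\mu,\qquad \int(U-\kappa)\,d\eta\le-c\,\delta r^d\osc(r)+CY.
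\end{equation}
For the second inequality we used that
$$\int(U-\kappa)h\chi\,d\mu=-\delta\int|U-\kappa'|\chi\,d\mu,$$
and that $\chi\mu\ge c\,dy$ on $B(x,r)$.

The density bound for $\omega$ gives $|G(\omega,\omega)|\le C\Lambda$ and
$$|g*\omega(y)|\le C\Lambda+C\log(1+|y-x|/r).$$
Hence, by \eqref{mass},
\begin{equation}\label{self}
\sum_j\chi(z_j)\big(|g*\omega(z_j)|+|G(\omega,\omega)|\big)\le Cr^d\Lambda.
\end{equation}

\smallskip
\emph{Step 2: the change in energy.}
After the move, the particles are independent with laws $\delta_{z_j}+\theta\gamma_j$, where $\gamma_j=\chi(z_j)(\omega-\delta_{z_j})$. Let
$$U_j=\sum_{i\ne j}g(\cdot-z_i)-g*\mu.$$
Then
$$T_\omega H-H=\theta\sum_j\gamma_j(U_j+\zeta)+\frac{\theta^2}2S,\qquad S=\sum_{i\ne j}G(\gamma_i,\gamma_j).$$
Here $\gamma_j(\zeta)\le0$ by \eqref{ass}. Introduce the localized energy
\begin{align*}
\calI&=\iint_{\ne}\chi(y)g(y-y')\,df(y)\,df(y')-\kappa f(\chi)\\
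&=\sum_j\chi(z_j)U_j(z_j)-\mu(\chi U)-\kappa f(\chi).
\end{align*}
Since $\eta$ has total mass $f(\chi)$,
$$\sum_j\gamma_j(U_j)=-\calI+\int(U-\kappa)\,d\eta-\sum_j\chi(z_j)\,g*\omega(z_j).$$
Using \eqref{eta} and \eqref{self}, we obtain
\begin{equation}\label{gain}
\frac{H-T_\omega H}\theta\ge\calI+c\,\delta r^d\osc(r)-CY-Cr^d\Lambda-\frac\theta2S.
\end{equation}
To estimate $\calI$ and $S$ we write $g=g_{<1}+g_{\mathrm{mid}}+g_{>t}$, where $g_{\mathrm{mid}}=g_{<t}-g_{<1}$. Note that $0\le g_{\mathrm{mid}}(0)\le C\Lambda$.

\smallskip
\emph{Step 3: lower bound for $\calI$.}
By \eqref{short} we have $g_{<1}*\mu\le C$ and $g_{<1}*(\chi\mu)\le C\chi$ on $M$. So $g_{<1}$ contributes at least $P-C\nu(\chi)$.

By Lemma \ref{gard}, $g_{\mathrm{mid}}$ contributes at least $D/2-g_{\mathrm{mid}}(0)\nu(\chi)$.

What remains of $\calI$ is
$$f\big(\chi\cdot(U_{>t}-\kappa)\big)-g_{>t}(0)\nu(\chi).$$
Lemma \ref{bern} and \eqref{comp} give $[\chi\cdot(U_{>t}-\kappa)]_{x,r}\le CW$, because $(3d+1)+(d+a)\le6d$. By Lemma \ref{stat} the first term is therefore $\bigO(Y)$. Altogether,
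\begin{equation}\label{Ilow}
\calI\ge P+D/2-Cr^d\Lambda-CY.
\end{equation}

\smallskip
\emph{Step 4: upper bound for $S$.}
The measure
$$\gamma=\sum_j\gamma_j=\nu(\chi)\omega-\chi\nu=\eta-\chi f$$
has total mass zero. By \eqref{self}, $S\le\iint_{\ne}g\,d\gamma\,d\gamma+Cr^d\Lambda$.

In the contribution of $g_{<1}$ we drop the cross term between $\nu(\chi)\omega$ and $-\chi\nu$, which is negative. The rest is at most $P+Cr^d$.

For $g_{\mathrm{mid}}$ we restore the diagonal, which is nonnegative. By Lemma \ref{gard}, \eqref{short} and \eqref{eta}, its contribution is at most
$$2\int_1^t\big(\|\chi f\|_\tau^2+\|\eta\|_\tau^2\big)\dtau\le C(D+Y+\delta^2r^{d+a}).$$

For $g_{>t}$, restoring the diagonal costs $\bigO(r^d\Lambda)$. If a function $\Phi$ satisfies $\sum_{j\le k}r^j|\nabla^j\Phi(y)|\le1+|y-x|/r$, then Lemma \ref{stat} and \eqref{eta} give
$$|\gamma(\Phi)|\le C(r^sW+\delta r^d).$$
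For $\tau\ge t$, the function $b_\tau(y-y')-b(0)$ and its mixed derivatives satisfy this hypothesis in both variables, up to a factor $Cr/\tau$. Applying the estimate twice and using \eqref{long}, we find
$$\iint g_{>t}\,d\gamma\,d\gamma\le C(r^sW+\delta r^d)^2\int_t^\infty\frac r\tau\,\dtau\le C(Y+\delta^2r^{d+a}).$$
Thus
\begin{equation}\label{Sup}
S\le C(P+D+r^d\Lambda+Y+\delta^2r^{d+a}).
\end{equation}

Insert \eqref{Ilow} and \eqref{Sup} in \eqref{gain}. If $\theta_0$ is small, the terms $P$ and $D$ from \eqref{Sup} are absorbed by those in \eqref{Ilow}. Lemma \ref{move} and \eqref{mass} finish the proof.
\end{proof}

\section{The local law}\label{iter}

We now iterate Lemma \ref{cacc}, starting at the macroscopic scale.

\begin{lem}\label{main}
There are $A>0$ and $c_2\in(0,\theta_0]$ such that, if $1\le r\le r_0L$ and $\Lambda(r)\le\lambda\le c_2r^a$, then
$$\Prob(\{Y(r)>A\lambda r^d\})\le Ce^{-\beta\lambda r^d}.$$
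For such $r$ and $\lambda$ we have $r\ge1/\eps$, and the inequality $Y(r)\le A\lambda r^d$ implies $W(r)\le c_1r^a$.
\end{lem}

\begin{proof}
Consider a scale $r'\in[1/\eps,r_0L]$ at which
\begin{equation}\label{small}
W(r')\le\min\{c_1,4^{-d}\theta\}\,r'^a.
\end{equation}
Then $\delta=\osc(r')/(2C_1\theta r'^a)$ is at most $1/2$. With this $\delta$, Lemma \ref{cacc} gives
$$r'^s\osc(r')^2\le4C_1^2\big(\theta Y(r')+\theta r'^d\Lambda(r')+\xi(r',\theta)\big).$$
By \eqref{two} and the identity $s+2a=d+a$,
$$Y(r'/K)\le2K^{2d}r'^s\osc(r')^2+2C_0^2K^{-d-a}Y(r').$$
Fix $K$ so large that $K^a\ge2$, $2C_0^2K^{-a}\le1/8$ and $C_0K^{-a}\le1/4$. Then fix $\theta\le\theta_0$ so small that $8C_1^2K^{3d}\theta\le1/8$. We conclude that \eqref{small} implies
\begin{equation}\label{rec}
Y(r'/K)\le\tfrac14K^{-d}Y(r')+C_2\big(r'^d\Lambda(r')+\xi(r',\theta)\big).
\end{equation}

Put $r_j=K^jr$ and $E_j=2^j\lambda r_j^d$ for $0\le j\le j_0$, where $j_0$ is the last index with $K^{j}r\le r_0L$. (In this proof the scale $r_j$ with $j=0$ means $r$ itself.) We have $1\le c_2r^a$, so for small $c_2$ we have $r\ge\max\{K,1/\eps\}$. Then $\Lambda(r_j)\le(1+j)\Lambda(r)\le2^j\lambda$, that is, $r_j^d\Lambda(r_j)\le E_j$. Also $n\Lambda(L)\le CE_{j_0}$.

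By Lemmas \ref{glob} and \ref{move}, we have
$$Y(r_{j_0})\le C_3E_{j_0}\qquad\text{and}\qquad \xi(r_j,\theta)\le E_j\quad(1\le j\le j_0)$$
outside an event of probability at most $2\sum_{j\ge0}e^{-\beta E_j}\le Ce^{-\beta\lambda r^d}$. Let $A=\max\{C_3,8K^dC_2\}$, and take $c_2$ so small that also $\sqrt{Ac_2}\le\min\{c_1,4^{-d}\theta\}$.

We show by downward induction that $Y(r_j)\le AE_j$ outside this event. If it holds for some $j$, then
$$W(r_j)^2\le A2^j\lambda r_j^a\le Ac_2r_j^{2a},$$
so \eqref{small} holds at $r_j$. If $j\ge1$, then $E_j=2K^dE_{j-1}$, and \eqref{rec} gives
$$Y(r_{j-1})\le(A/2+4K^dC_2)E_{j-1}\le AE_{j-1}.$$
The case $j=0$ is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{law}]
For later use we prove the estimate for the larger quantity
$$\calE^*(x,r)=\calE(x,r)+\sup_{B(x,1)}|\nabla U_{>1}|^2.$$
Define $r'$ by $r'^d\Lambda(r')=C'E$. Here the constant $C'\ge1$ is so large that $r'\ge r/\eps$ and $\Lambda(r')\le c_2r'^a$ for all admissible $r$ and $E$.

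Suppose first that $r'\le r_0L$. Apply Lemma \ref{main} at the scale $r'$ with $\lambda=\Lambda(r')$, and then Lemma \ref{cacc} with $\theta=\theta_0$ and $\delta=0$. Outside an event of probability $Ce^{-\beta E}$ we get
$$Y(r')+\nu(\chi)+P+D\le CE,$$
where $\chi,P,D$ refer to the scale $r'$. Since $r\le t=\eps r'$, this gives $\calE(x,r)\le CE$. On $B(x,1)$, Lemma \ref{bern} and \eqref{sob} give
$$|\nabla U_{>1}|\le|\nabla U_{>t}|+\int_1^t|\nabla u_\tau|\,\dtau\le CW(r')+CD^{1/2}\le CE^{1/2}.$$

If instead $r'>r_0L$, then $n\Lambda(L)\le CE$. By \eqref{sob} we have $\calE^*(x,r)\le C\calE_\infty$, and Lemma \ref{glob} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rig}]
Take $c=c_2$. The second estimate follows from Lemmas \ref{stat} and \ref{main}, since $s+a/2=(d+s)/2$.

For the first, apply Lemma \ref{cacc} with $\delta=1/2$ and $\theta=\lambda r^{-a}\le\theta_0$. If $Y(r)\le A\lambda r^d$ and $\xi(r,\theta)\le\lambda^2r^s$, then every term on the right is $\bigO(\lambda r^d)$, so $\osc(r)\le C\lambda$. The exceptional probability is at most $Ce^{-\beta\lambda r^d}+e^{-\beta\lambda^2r^s}$, and $\lambda r^d\ge\lambda^2r^s$.
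\end{proof}

\section{Separation}\label{sepa}

We now prove Theorem \ref{sep}. For $n<n_0$, statements (ii) and (iii) are trivial. So is (i), because the minimal energy is finite and $g$ is bounded below on the sphere. We thus let $n\ge n_0$ and work on the magnified sphere $M$, where all points are bulk points with $r_0=2$.

For a minimizer, Theorem \ref{law} holds at all $x\in M$ simultaneously. Taking $x=z_i$ and $r=1$, we get
$$g_{<1}(z_i-z_j)\le\calE(z_i,1)\le C,\qquad j\ne i.$$
Since $g_{<1}(y)\to\infty$ as $y\to0$, this proves (i).

By Theorem \ref{rig} there is a constant $r_*\ge K$ such that $\osc(x,r)\le C\Lambda(r)$ for $r_*\le r\le2L$. We may assume that $2L\ge r_*$. As $B(x,2L)=M$, we have $W(x,2L)\le\osc(x,2L)$. By \eqref{two} and our choice of $K$,
$$W(x,r/K)\le CK^d\Lambda(r)+\tfrac14W(x,r).$$
Moreover $\Lambda(r)\le2\Lambda(r/K)$ when $r/K\ge r_*$. Induction now gives $W(x,r)\le C\Lambda(r)$ for all $r=2LK^{-j}\ge r_*$, and \eqref{comp} extends this to all $1\le r\le2L$. Hence, by Lemma \ref{stat},
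\begin{equation}\label{sharp}
|f(\varphi)|\le Cr^s\Lambda(r)[\varphi]_{x,r},\qquad x\in M,\quad1\le r\le2L.
\end{equation}

If $B(x,r)$ contains no particle, a bump function supported there has $|f(\varphi)|\ge cr^d$. Then \eqref{sharp} forces $r\le C$, which proves (ii).

Finally let $D\subset M$ be a cap. For $t\ge1$, the points within distance $t$ of $\partial D$ form a set of volume at most $CtL^{d-1}$. A Whitney partition of unity therefore gives
$$\mathbf 1_D=\varphi_0+\sum_{i\ge1}\varphi_i.$$
Here $0\le\varphi_0\le1$ is supported within a bounded distance of $\partial D$. For $i\ge1$ we have $[\varphi_i]_{x_i,t_i}\le C$ for some $x_i\in M$ and some dyadic $t_i\in[1,2L]$, and each value $t$ occurs for at most $C(L/t)^{d-1}$ indices.

By (i), $|f(\varphi_0)|\le CL^{d-1}$. If $s<d-1$, then \eqref{sharp} gives
$$|f(D)|\le CL^{d-1}\Big(1+\sum_{j\ge0}2^{j(s-d+1)}\Lambda(2^j)\Big)\le CL^{d-1}.$$
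Division by $n=L^d$ proves (iii). $\qed$

\section{Equicontinuity of the one-point functions}\label{equic}

We turn to Theorem \ref{equi}. Constants may now depend on $\beta$. Let $B=B(x,1)$, and take $n_0$ so large that $r_0L\ge1$. Then $\zeta=0$ on $B$. So for $z_j,y\in B$ the one-particle Lagrange function is $\ell_j(y)=e^{U_j(z_j)-U_j(y)}$, with $U_j$ as in the proof of Lemma \ref{cacc}.

Given the other particles and the event $z_j\in B$, the density of $z_j$ is proportional to $\ell_j^\beta$. This gives a local form of the identity in \cite{A,AT}:
\begin{equation}\label{one}
R_n^\beta(y)=\E\sum_{z_j\in B}\frac{\ell_j(y)^\beta}{\int_B\ell_j^\beta}=\E\sum_{z_j\in B}\frac{e^{-\beta U_j(y)}}{\int_Be^{-\beta U_j}},\qquad y\in B.
\end{equation}

Consider the random variable
$$\calK=1+\sup_B|\nabla U_{>1}|+\sum_ie^{-|z_i-x|/2}.$$
For $2\le\tau\le3$, the last sum is at most $C\,b_\tau*\nu(x)\le C(1+|u_\tau(x)|)$. Thus \eqref{sob} gives $\calK^2\le C(1+\calE^*(x,3))$. By the proof of Theorem \ref{law}, $\calK$ has a sub-Gaussian tail. Consequently $\E e^{A\calK}$ is bounded uniformly in $n$, for each fixed $A$.

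Write $U_j=v_j+q_j$, where
$$q_j=\sum_{i\ne j}g_{<1}(\cdot-z_i),\qquad v_j=U_{>1}-g_{>1}(\cdot-z_j)-g_{<1}*\mu.$$
Then $q_j\ge0$ and $\int_Bq_j\le C\calK$. Since $\nabla g_{>1}$ and $g_{<1}*\mu$ are bounded, $|v_j-v_j(x)|\le C\calK$ on $B$. Jensen's inequality gives
\begin{equation}\label{den}
\int_Be^{-\beta U_j}\ge c\,e^{-\beta v_j(x)-C\calK}.
\end{equation}
Each quotient in \eqref{one} is thus at most $Ce^{C\calK}$, and there are at most $C\calK$ of them. This proves that $R_n^\beta\le C$ on $B$.

If $s<d-1$, then $\nabla g_{<1}$ is integrable over $M$, so $|\nabla v_j|\le C\calK$ on $B$. Furthermore,
$$|\nabla g_{<1}(y)|\,e^{-\beta g_{<1}(y)}\le Ce^{-|y|/2}.$$
Indeed, near $0$ the left hand side is bounded if $s>0$, and it is $\bigO(|y|^{\beta-1})$ if $s=0$. This is the only place where we use that $\beta\ge1$. It follows that $e^{-\beta q_j}$ is Lipschitz on $B$, with constant at most $C\calK$.

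Together with \eqref{den}, this shows that each quotient in \eqref{one} has Lipschitz constant at most $Ce^{C\calK}$ on $B$. Summing over $j$ and taking expectations, we obtain the second part of Theorem \ref{equi}. $\qed$

\section{Concluding remarks}\label{conc}

\subsection{The role of the exponent}
When $s\le d-2$ the kernel $g$ is superharmonic, so one may try to average each particle over a small sphere, as in \cite{Th,AT}. However, the Laplacian of the magnified external potential has size $L^{a-2}$, which is unbounded precisely when $s<d-2$. The moves in Section \ref{lagr} avoid this difficulty, since they see the external field only through $U$ and the sign of $\zeta$.

\subsection{Limitations}
For $s=0$, Theorem \ref{law} contains a factor $\log r$. It arises because the particles are reinserted independently of each other. It is harmless at the microscale, and thus for Theorems \ref{equi} and \ref{sep}. It is absent for the planar Coulomb gas \cite{AS}, and we expect that it can be removed in every dimension.

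Our estimates concern the bulk, and they assume that the equilibrium density is bounded. Every bounded, compactly supported density on $\R^d$ arises from a potential satisfying \eqref{ass}, for example from $Q=-g*\sigma+\operatorname{dist}(\cdot,\supp\sigma)^2$. On the other hand, the quadratic potential is excluded when $s<d-2$, because its equilibrium measure is then unbounded or singular at the edge. We leave that case, and local laws at the edge, open.

\end{document}
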